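\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\keywords{Global Torelli problem, irregular varieties, Albanese variety,
abelian covers, period map, generic vanishing.}
\subjclass[2020]{14C34, 14D07, 14F10, 14K12.}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{thml}{Theorem}
\renewcommand{\thethml}{\Alph{thml}}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\sC}{\mathcal{C}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\sR}{\mathcal{R}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\mC}{\mathbb{C}}
\newcommand{\mQ}{\mathbb{Q}}
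\newcommand{\mR}{\mathbb{R}}
\newcommand{\mT}{\mathbb{T}}
\newcommand{\mZ}{\mathbb{Z}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ker}{\mathrm{Ker}\,}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\supp}{\mathrm{supp}\,}
\newcommand{\Hpr}{H_{\mathrm{pr}}}
\newcommand{\Ls}{\Lambda^{\sharp}}

\title[Abelian covers and the global Torelli problem]
{Periods of abelian covers and the global Torelli problem for irregular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a global Torelli theorem for \'etale covers of irregular varieties
of any dimension. Let $X$ and $X'$ be smooth projective varieties whose
Albanese morphisms have degree $1$ and whose Albanese images have trivial
stabilizer. If sufficiently deep abelian covers of $X$ and $X'$ of the same
prime exponent have isomorphic polarized Hodge structures on the primitive
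middle cohomology, then $X$ and $X'$ are birational, and so are the covers.
The varieties are not assumed to be general in moduli, and the isomorphism is
not assumed to respect the covering groups. It follows that finitely many
period maps separate all such canonically polarized varieties with a given
Hilbert polynomial.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
A vector with integer coordinates and bounded length has a bounded number of
nonzero coordinates, whatever the dimension of the space which contains it.
In this paper we apply this remark to the matrix of a Hodge isometry between
two \'etale covers of large degree. It turns the isometry into an algebraic
relation among periods, and from that relation we reconstruct the variety.

\subsection{Main results}
Let $X$ be a smooth complex projective variety of dimension $n\geq1$ with an
ample class $h$. We write $a\colon X\to A=V/\Lambda$ for its Albanese
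morphism and $Y=a(X)$. The objects attached to a second variety $X'$, always
of the same dimension, carry a prime.

\begin{defn}
The variety $X$ is \emph{admissible} if $a\colon X\to Y$ has degree $1$ and
$Y+c\neq Y$ for every nonzero $c\in A$.
\end{defn}

Admissible varieties are of general type. Conversely, every variety of
general type with Albanese morphism of degree $1$ is birational to an \'etale
cover of an admissible one; see subsection \ref{examples}.

For a unitary character $\chi$ of $\Lambda$ the twisted cohomology
$H^n(X,\chi)$ has a Hodge decomposition. This space depends algebraically on
$\chi$, but its Hodge decomposition does not. We first show that the way the
decomposition varies determines $Y$.

\begin{thml}
Let $X$ and $X'$ be admissible varieties with the same Albanese variety.
Suppose that for general unitary $\chi$ there is a morphism of Hodge
structures $H^n(X,\chi)\to H^n(X',\chi)$ which is nonzero on holomorphic
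forms and is a rational function of $\chi$, defined over $\mQ$. Then $Y'$ is
a translate of $Y$.
\end{thml}

See Definition \ref{hodgematrix} and Theorem \ref{translation} for a more
precise statement.

Let $p$ be a prime. A \emph{$p$-cover} of $X$ is the connected \'etale cover
$X_G\to X$ defined by a surjection of $\Lambda$ onto an abelian group $G$ of
exponent $p$. We fix a norm on $\Lambda$, and we call \emph{depth} of the
cover the smallest norm of a nonzero element of $\Ker(\Lambda\to G)$. Given
$R$, the cover with $G=\Lambda/p\Lambda$ has depth $>R$ for all large $p$. So
do all cyclic covers of degree $p$, apart from a proportion $O(1/p)$.

We denote by $\Hpr(X_G)$ the primitive part of
$H^n(X_G,\mZ)/\text{torsion}$ with respect to the pull-back of $h$. A
\emph{Hodge isometry} is an isomorphism of lattices which preserves the cup
product and the Hodge decomposition. Our main result is:

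\begin{thml}
Let $X$ and $X'$ be admissible varieties. There is a number $R$ with the
following property. If $p$ is a prime, $X_G$ and $X'_{G'}$ are $p$-covers of
depth $>R$, and there is a Hodge isometry
$$\Hpr(X_G)\cong\Hpr(X'_{G'}),$$
then there is a birational map $X\dashrightarrow X'$ which lifts to a
birational map $X_G\dashrightarrow X'_{G'}$.
\end{thml}

See subsection \ref{thetheorem}. The only datum in Theorem B is a polarized
Hodge structure of weight $n$. We are given neither the Albanese variety nor
the action of $G$. In families we obtain:

\begin{thml}
Let $\pi\colon\sX\to B$ be a smooth polarized projective family over a base
of finite type. Denote by $X_{b,p}$ the cover of the fiber $X_b$ with group
$\Lambda/p\Lambda$. There are finitely many primes $p_1,\dots,p_s$ such that
two admissible fibers $X_b$ and $X_{b'}$ are birational whenever
$\Hpr(X_{b,p_i})$ and $\Hpr(X_{b',p_i})$ are Hodge isometric for
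$i=1,\dots,s$.
\end{thml}

See subsection \ref{families}, and Corollary \ref{moduli} for the resulting
injective period map on moduli.

\subsection{Torelli-type problems}
The global Torelli problem asks whether a polarized Hodge structure
determines the variety it comes from. The classical positive answers concern
special classes, such as curves, K3 surfaces, and cubic threefolds and
fourfolds; see \cite{CMP} for an introduction. For large classes of varieties
of general type the known theorems are infinitesimal or generic, as for
hypersurfaces \cite{Do}, \cite{Gr}, \cite{Vo}. They rest on the differential
of the period map, and so they do not compare two given varieties.

For irregular varieties, infinitesimal Torelli theorems are proved in
\cite{Re} and \cite{Bl}, and counterexamples are given in \cite{BC}. Our
starting point is the paper \cite{RZ} of Rizzi and Zucconi, which builds on
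\cite{PZ}. They consider a family with Albanese morphisms of degree $1$ in
which the holomorphic $1$-forms and $n$-forms extend to the total space. They
show that the fibers are birational, provided that the canonical image lies
on no adjoint quadric. Theorem B treats essentially the same class of
varieties. It needs no condition on the canonical image and no family joining
$X$ to $X'$, so it applies also to rigid varieties and to varieties in
different components of moduli. The price is the passage to a cover. We make
no claim on the Hodge structure of $X$ itself, and our proof does not compute
$R$.

Covers have long been used to obtain Torelli theorems for particular
surfaces, starting from Enriques surfaces; see \cite{FNWZ} for a recent
generic Torelli theorem of this kind. Twisted cohomology of subvarieties of
abelian varieties is central in the work of Lawrence and Sawin \cite{LS} and
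in \cite{JKLM}, where its monodromy in families is computed. Its Hodge
decomposition is used in \cite{KLM}. The closest result to Theorem A that we
know is Kr\"amer's Tannakian Torelli theorem \cite{Kr}, which recovers a
subvariety from a representation of its convolution group rather than from
periods.

The proof of Theorem B has three parts. In section 2 we describe the linear
relations among twisted periods and we deduce Theorem A. Here we rely on
generic vanishing for Hodge modules \cite{KW}, \cite{Sc}, \cite{PPS}. In
section 3 we treat isometries which respect most eigenspaces of $G$, and we
recover the Albanese variety from the growth of the periods. In section 4 we
reduce to this case by Sylow's theorem. This last device is borrowed from the
isomorphism problem for Cayley graphs \cite{Ba}.

\section{The theory of twisted periods}

\subsection{Characters and Hodge modules}
By a lattice we mean a free abelian group $\Lambda$ of finite rank. We set
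$\mT(\Lambda)=\Hom(\Lambda,\mC^*)$, we denote by $T(\Lambda)$ the subgroup of
unitary characters, and we view $\mC[\Lambda]$ as the ring of regular
functions on $\mT(\Lambda)$. A property holds for \emph{general} $\chi$ if it
holds outside the zero set of a nonzero element of $\mC[\Lambda]$. The torus
$T(\Lambda)$ is totally real of maximal dimension. Hence a holomorphic
function on a connected open subset of $\mT(\Lambda)$ is zero if it vanishes
on a nonempty open subset of $T(\Lambda)$.

Let $A=V/\Lambda$ be an abelian variety. A character $\chi$ defines a local
system $L_\chi$ and a line bundle $P_\chi$ on $A$. Their sections are
functions $s$ on $V$ with \emph{multiplier} $\chi$, that is,
$\lambda^*s=\chi(\lambda)s$ for $\lambda\in\Lambda$. Every character is
uniquely of the form $\chi_0e^\ell$, with $\chi_0$ unitary and $\ell\in V^*$
complex linear. The holomorphic homomorphism
$$\kappa\colon\mT(\Lambda)\to\widehat A,\qquad \chi\mapsto P_\chi,$$
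has kernel $\{e^\ell\}$ and identifies $T(\Lambda)$ with $\widehat A$.

Let $f\colon Z\to A$ be a morphism from a smooth projective variety of
dimension $m$, and let $\widetilde Z=Z\times_AV$. We write $H^j(Z,\chi)$ for
the cohomology of the complex of forms on $\widetilde Z$ with multiplier
$\chi$. Such classes can be integrated over compact cycles of $\widetilde Z$.
Translating the cycle by $\lambda$ multiplies the integral by
$\chi(\lambda)$.

We use right $\sD$-modules, and we need the following known results.

\medskip\noindent
(H1) (\cite{Sa1}, \cite{Sa2}; see \cite{PPS} for the decomposition over
$\mC$.) A direct summand $\sC$ of $f_*\mQ_Z[m]$ in the derived category of
mixed Hodge modules is the direct sum of its shifted cohomology modules. The
filtered $\sD$-module of $\mathcal H^0\sC$ is a direct sum of filtered
modules $(\sN,F)$ with $\sN$ simple. The decomposition can be chosen so that
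complex conjugation permutes the perverse sheaves $K=\DR(\sN)$. We call these
the \emph{simple summands} of $\sC$. If the support of $K$ has dimension $d$,
then $K$ is generically a complex variation of Hodge structure of weight
$m-d$, and $\overline K$ is the conjugate variation. Let $i(K)$ be the
largest $i$ such that a Hodge type $(i,j)$ occurs in it. The first nonzero
step of $F$ is the coherent sheaf $S=F_{-i(K)-d}\,\sN$. For unitary $\chi$
the classes of the sections of $S\otimes P_\chi$ therefore lie in
$$H^0(A,K\otimes L_\chi)\cap F^{i(K)+d}H^m(Z,\chi).$$

\medskip\noindent
(H2) (\cite{KW}, \cite{Sc}.) If $K$ is a perverse sheaf on $A$ and $\chi$ is
general, then $H^j(A,K\otimes L_\chi)=0$ for $j\neq0$. So
$H^0(A,K\otimes L_\chi)$ has dimension equal to the Euler characteristic
$e(K)$. Suppose that $K$ is simple. If $e(K)=0$, the support of $K$ is stable
under a nonzero abelian subvariety. If $e(K)>0$, the vanishing holds outside
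a subvariety of $\mT(\Lambda)$ of codimension at least $4$.

\medskip\noindent
(H3) (\cite{PPS}, \cite{PP}.) If $K$ is a simple summand with $e(K)>0$, then
$S$ is M-regular. In particular $H^0(A,S\otimes P)\neq0$ for every
$P\in\widehat A$.

\subsection{Linear relations among periods}
We denote a sheaf on $A$ and its pull-back to $V$ by the same letter. For a
simple summand $K$, the space $H^0(V,K)$ is a direct summand of
$H^m(\widetilde Z,\mC)$.

\begin{thm}\label{linear}
Let $K$ be a simple summand with $e(K)>0$ and let
$\Gamma\in H_m(\widetilde Z,\mC)$. Suppose that $\int_\Gamma$ vanishes on the
classes of $H^0(A,S\otimes P_\chi)$ for general unitary $\chi$. Then
$\int_\Gamma$ vanishes on $H^0(V,K)$, and hence on $H^0(A,K\otimes L_\chi)$
for every $\chi$.
\end{thm}
\begin{proof}
Represent $\Gamma$ by a cycle, and take a closed ball $D\subset V$ whose
interior contains its image. Then $\int_\Gamma$ factors through $H^0(D,K)$.
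Since $D$ is a compact Stein set and $\sN$ is a union of coherent
$\sO$-modules,
$$H^0(D,K)=\sN(D)\Big/\sum_i\sN(D)\,\partial_i,$$
where the $\partial_i$ are a basis of constant vector fields. So
$\int_\Gamma$ gives a linear form $\gamma$ on $\sN(D)$, and we have to show
that $\gamma=0$.

We first check that $\gamma$ is continuous on $H^0(V,S)$. The direct image
$f_+\omega_{\widetilde Z}$ is computed by smooth forms on $\widetilde Z$ with
coefficients in the polynomial ring in the $\partial_i$. A section
$s\in\sN(D)$ is thus represented near $f^{-1}(D)$ by a finite sum
$\sum\alpha_J\otimes\partial^J$, where the $\alpha_J$ are $m$-forms. For $g$
holomorphic near $D$ we have
\begin{equation}\label{continuity}
\gamma(sg)=\sum_J\int_\Gamma f^*(\partial^Jg)\,\alpha_J,
\end{equation}
which is continuous for uniform convergence on $D$. On a larger open ball
finitely many sections generate $S$. By the open mapping theorem, $\gamma$ is
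continuous on the Fr\'echet space of sections of $S$ over that ball, and so
on $H^0(V,S)$.

Let $U\subset\widehat A$ be the open set where $h^0(S\otimes P)$ is minimal.
Over the connected set $\kappa^{-1}(U)$ the subspaces
$H^0(A,S\otimes P_\chi)\subset H^0(V,S)$ form a holomorphic vector bundle,
which is nonzero by (H3). By continuity $\gamma$ defines a holomorphic
section of its dual. This section vanishes at general unitary characters, so
it is zero. Choose $\chi\in\kappa^{-1}(U)$ and a nonzero section $s$ of $S$
with multiplier $\chi$. Since $se^\ell$ has multiplier $\chi e^\ell$, we get
$\gamma(se^\ell)=0$ for all $\ell\in V^*$. Linear combinations of
exponentials approximate polynomials. Hence $\gamma(sg)=0$ for every $g$
holomorphic near $D$, by (\ref{continuity}).

The submodule $s\sD_V$ is stable under $\Lambda$, so it descends to a nonzero
coherent submodule of $\sN$ on $A$. As $K$ is simple, $s\sD_V=\sN$. The
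kernel of $\sD_V\to\sN$ is a union of coherent $\sO$-modules, and therefore
$\sN(D)=s\sD_V(D)$. Every differential operator has the form
$g+\sum\Delta_i\partial_i$ with $g$ a function. Thus the classes of the
sections $sg$ span $H^0(D,K)$, and $\gamma=0$.
\end{proof}

Now let $X$ be admissible. Fix a decomposition
$a_*\mQ_X[n]=\IC_Y\oplus\sR$, where $\sR$ is supported on a proper closed
subset of $Y$. Set
$$I_\chi=H^0(A,\IC_Y\otimes L_\chi)\subset H^n(X,\chi),\qquad
E_\chi=H^0(X,\omega_X\otimes a^*P_\chi).$$
The first step of the Hodge filtration of $a_*\mQ_X[n]$ is
$Ra_*\omega_X=a_*\omega_X$. It is torsion free on $Y$, so it belongs to the
summand $\IC_Y$, and the classes of $E_\chi$ lie in $I_\chi$. By (H2) we have
$e(\IC_Y)>0$. By (H3) the generic dimension $k$ of $E_\chi$ is positive.

For $\mu\in H^n_c(\widetilde X,\mC)$ we put
$\mu_\chi=\sum_\lambda\chi(\lambda)^{-1}\lambda^*\mu\in H^n(X,\chi)$. If
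$\alpha\in H^n(X,\chi)$, then
$\int_X\alpha\wedge\mu_{\chi^{-1}}=\int_{\widetilde X}\alpha\wedge\mu$ is the
integral of $\alpha$ over the cycle dual to $\mu$.

\begin{lem}\label{basis}
There are classes $\mu_1,\dots,\mu_r\in H^n_c(\widetilde X,\mZ)$, killed by
$h$, such that for general $\chi$:
\begin{itemize}
\item[(i)] the $\mu_{i,\chi}$ form a basis of $I_\chi$;
\item[(ii)] the matrix $M(\chi)$ with entries
$M_{ij}(\chi)=\int_X\mu_{i,\chi}\wedge\mu_{j,\chi^{-1}}$ is invertible; here
$M_{ij}\in\mZ[\Lambda]$;
\item[(iii)] if $\chi$ is unitary, $I_\chi$ is a Hodge substructure of
$H^n(X,\chi)$ whose $(n,0)$-part is $E_\chi$, of dimension $k$. In the basis
{\rm(i)} its Hodge decomposition is continuous in $\chi$.
\end{itemize}
\end{lem}
\begin{proof}
By (H2), a morphism of complexes which is zero on ${}^p\mathcal H^0$ induces
zero on $H^0(A,-\otimes L_\chi)$ for general $\chi$. This applies to the cup
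product $h\colon\IC_Y\to a_*\mQ_X[n+2]$ and to the morphism from $\IC_Y$ to
the dual of $\sR$ given by Poincar\'e duality. Indeed in both cases
${}^p\mathcal H^0$ of the target has support smaller than $Y$. So for general
$\chi$ the space $I_\chi$ is primitive, and it pairs perfectly with
$I_{\chi^{-1}}$.

The cohomology with compact support of $\widetilde X$ is computed by a finite
complex of free $\mZ[\Lambda]$-modules of finite rank. Hence
$\mu\mapsto\mu_\chi$ identifies the fiber of $H^j_c(\widetilde X,\mQ)$ at a
general $\chi$ with $H^j(X,\chi)$, and the fiber of the summand
$H^0_c(V,\IC_Y)$ with $I_\chi$. Choose a maximal linearly independent set in
this summand. Its products with $h$ are torsion elements. After
multiplication by a nonzero element of $\mZ[\Lambda]$ we obtain the $\mu_i$.

The projector onto $\IC_Y$ is real and filtered, so $I_\chi$ is a Hodge
substructure. The Hodge numbers of $H^n(X,\chi)$ are upper semicontinuous,
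and their sum is constant for general $\chi$. Thus they are locally constant
there, and the spaces of harmonic forms vary continuously.
\end{proof}

From now on we fix the $\mu_i$ and a set of general characters, stable under
inversion, on which the lemma holds. The linear forms
$\alpha\mapsto\int_{\widetilde X}\alpha\wedge\mu_j$ are called the
\emph{period coordinates} on $I_\chi$. They differ from the coordinates in
the basis $\mu_{i,\chi}$ by the matrix $M$.

\begin{cor}\label{norelation}
Let $w_1,\dots,w_r\in\mC[\Lambda]$. Suppose that $\sum c_jw_j(\chi)=0$
whenever $\chi$ is general unitary and $\sum c_j\mu_{j,\chi}\in E_\chi$. Then
$w_1=\dots=w_r=0$.
\end{cor}
\begin{proof}
After multiplication by $\det M$, the linear form $\sum c_jw_j$ is a
combination of period coordinates with coefficients in $\mC[\Lambda]$. So it
is the integral over a compact cycle, and Theorem \ref{linear} applies to
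$K=\IC_Y$.
\end{proof}

\subsection{The Translation Theorem}
Let $X$ and $X'$ be admissible, and let $\Lambda_1$ be a lattice containing
both $\Lambda$ and $\Lambda'$. For a character $\chi$ of $\Lambda_1$ we
define $I_\chi$ and $I'_\chi$ by restricting $\chi$.

\begin{defn}\label{hodgematrix}
A \emph{Hodge matrix} from $X$ to $X'$ over $\Lambda_1$ is a matrix $\Phi$
with entries in the fraction field of $\mQ[\Lambda_1]$ such that, for general
unitary $\chi$, the map
$$I_\chi\to I'_\chi,\qquad
\mu_{i,\chi}\mapsto\sum_j\Phi_{ij}(\chi)\,\mu'_{j,\chi},$$
preserves the Hodge decomposition.
\end{defn}

A morphism as in Theorem A gives a nonzero Hodge matrix, by restriction to
$I_\chi$ and projection to $I'_\chi$.

\begin{thm}[Translation Theorem]\label{translation}
Suppose that $V=V'$ and that $\Lambda$ and $\Lambda'$ are contained in a
discrete subgroup $\Lambda_1$ of $V$.
\begin{itemize}
\item[(i)] If there is a nonzero Hodge matrix from $X$ to $X'$ over
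$\Lambda_1$, then $\Lambda=\Lambda'$ and $Y'$ is a translate of $Y$.
\item[(ii)] Every Hodge matrix from $X$ to $X$ over $\Lambda$ is scalar.
\end{itemize}
\end{thm}
\begin{proof}
Let $A_1=V/\Lambda_1$, with isogenies $\epsilon\colon A\to A_1$ and
$\epsilon'\colon A'\to A_1$. Consider
$$f\colon Z=X\times X'\to A_1,\qquad f(x,x')=\epsilon a(x)-\epsilon'a'(x').$$
Let $\sC$ be the direct image of
$\epsilon_*\IC_Y\boxtimes\epsilon'_*\IC_{Y'}$ under the difference map of
$A_1$. It is a direct summand of $f_*\mQ_Z[2n]$. By the K\"unneth formula and
(H2), for general $\chi$ we have
\begin{equation}\label{kunneth}
I_\chi\otimes I'_{\chi^{-1}}=\bigoplus_KH^0(A_1,K\otimes L_\chi)
\subset H^{2n}(Z,\chi),
\end{equation}
where $K$ runs over the simple summands of $\sC$ with $e(K)>0$.

A Hodge matrix $\Phi$ is determined by the linear form
$\alpha\otimes\alpha'\mapsto\int_{X'}\Phi(\alpha)\wedge\alpha'$ on
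(\ref{kunneth}). For general unitary $\chi$ this form vanishes on $F^{n+1}$.
Write it in period coordinates and clear the denominators. It becomes the
integral over a cycle $\Gamma\in H_{2n}(\widetilde Z,\mQ)$, which is a
$\mQ[\Lambda_1]$-linear combination of images of product cycles under
$\widetilde X\times\widetilde X'\to\widetilde Z$.

Let $K$ be a summand in (\ref{kunneth}) whose support has dimension $d>0$.
Its Hodge types $(i,j)$ satisfy $i+j=2n-d$, so $\max(i,j)+d>n$. Hence
$i(K)+d\geq n+1$ or $i(\overline K)+d\geq n+1$. By (H1) and Theorem
\ref{linear}, $\int_\Gamma$ vanishes on $H^0(V,K)$ or on
$H^0(V,\overline K)$. Since $\Gamma$ is real, it vanishes on both.

So the linear form is determined by its restriction to the skyscraper
summands. Each of these contributes a line to (\ref{kunneth}). Their number
therefore bounds the dimension of the space of Hodge matrices over the
fraction field of $\mQ[\Lambda_1]$. The number of skyscraper summands at a
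point $c$ is at most the dimension of the stalk cohomology $H^0(\sC_c)$. Let
$t_c$ be the translation by $c$. By proper base change and Verdier duality,
$$H^0(\sC_c)=H^0(A_1,t_c^*\epsilon_*\IC_Y\otimes\epsilon'_*\IC_{Y'})
=\Hom(t_c^*\epsilon_*\IC_Y,\epsilon'_*\IC_{Y'})^\vee .$$
The last two sheaves have strict supports $\epsilon(Y)-c$ and
$\epsilon'(Y')$. In case (ii) the stalk is thus zero for $c\neq0$ and a line
for $c=0$, which proves (ii).

In case (i) we get $\epsilon(Y)-c=\epsilon'(Y')$ for some $c$. Let
$\widetilde Y$ be the preimage of $Y$ in $V$. It is irreducible because
$\widetilde X$ is connected, and its translates by $\Lambda_1$ are the
components of the preimage of $\epsilon(Y)$. The same holds for
$\widetilde Y'$, so $\widetilde Y'$ is a translate of $\widetilde Y$. By
admissibility their stabilizers in $V$ are $\Lambda'$ and $\Lambda$. Hence
$\Lambda=\Lambda'$.
\end{proof}

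\section{An equivariant Torelli-type theorem}

In this section $X$ and $X'$ are admissible.

\subsection{The growth of periods}
The Translation Theorem assumes that $V=V'$. We now show that Hodge matrices
force this equality.

\begin{lem}\label{plucker}
There are an ample line bundle $\sL$ on $\widehat A$ and a holomorphic
section $\mathbf s$ of $\kappa^*\sL\otimes\bigwedge^k\mC^r$ on $\mT(\Lambda)$
such that:
\begin{itemize}
\item[(i)] for general unitary $\chi$, $\mathbf s(\chi)$ is a Pl\"ucker
vector of $E_\chi\subset I_\chi$ in period coordinates;
\item[(ii)] the divisorial part of the zero set of $\mathbf s$ lies in an
algebraic hypersurface;
\item[(iii)] given a smooth metric on $\sL$, there is $C$ such that
$\log\|\mathbf s(\chi_0e^\ell)\|\leq C(1+|\ell|)$ for all unitary $\chi_0$
and all $\ell\in V^*$.
\end{itemize}
\end{lem}
\begin{proof}
Let $(\sN,F)$ be the filtered module of $\IC_Y$. Let $U\subset\widehat A$ be
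the Zariski open set of those $P$ for which
$\mathrm{gr}^F\DR(\sN)\otimes P$ has hypercohomology only in degree $0$. For
unitary $\chi$ the spectral sequence of the filtered complex
$\DR(\sN)\otimes L_\chi$ degenerates at $E_1$, since it is a summand of the
Hodge--de Rham spectral sequence of $X$. By (H2) the complement of $U$ has
real codimension at least $4$, that is, complex codimension at least $2$. For
every $\chi\in\kappa^{-1}(U)$, unitary or not, the $E_1$-term lies in total
degree $0$. So $E_\chi$ has dimension $k$ and injects into $I_\chi$.

The spaces $H^0(X,\omega_X\otimes a^*P)$ form a vector bundle $\sE$ on $U$.
Let $\sL$ be the extension of $\det\sE^\vee$ to $\widehat A$. The period
coordinates give a holomorphic map $\kappa^*\sE\to\sO^r$. Its $k$-th exterior
power extends to $\mT(\Lambda)$ by Hartogs' theorem, and this is $\mathbf s$.
It does not vanish at general characters of $\kappa^{-1}(U)$. This gives (i)
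and (ii).

The periods of $e^\ell\omega$ are integrals over fixed compact cycles. Hence
(iii) holds as long as $P_{\chi_0}$ stays in a compact subset of $U$. Near
any other point of $\widehat A$ take a holomorphic section $\tau$ of
$\kappa$. We apply the maximum principle to
$P\mapsto\mathbf s(\tau(P)e^\ell)$ on a family of parallel discs whose
boundaries lie in a compact subset of $U$. This gives the bound near that
point, and (iii) follows by compactness.

It remains to see that $\sL$ is ample. For $y\in A$ let $\sP_y$ be the
corresponding line bundle on $\widehat A$. Evaluation at $x\in X$ is a map
$\sE\to\sP_{a(x)}$. The determinant of the evaluations at general points
$x_1,\dots,x_k$ is a nonzero section of $\sL\otimes\sP_y$, where
$y=\sum a(x_i)$. Let $A_0\subset\widehat A$ be the identity component of the
group of translations which preserve $\sL$. An effective line bundle with the
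Chern class of $\sL$ is trivial on $A_0$, and it is ample if $A_0=0$. So
$\sP_y|_{A_0}$ does not depend on the $x_i$, that is,
$X\to A\to\widehat{A_0}$ is constant. Since $Y$ generates $A$, we have
$A_0=0$.
\end{proof}

\begin{prop}\label{albanese}
Let $\Ls$ be a lattice containing $\Lambda$ and $\Lambda'$. Suppose that
there are Hodge matrices over $\Ls$ from $X$ to $X'$ and from $X'$ to $X$,
which induce isomorphisms between $E_\chi$ and $E'_\chi$ for a dense set of
unitary $\chi$. Then $\Lambda\otimes\mR=\Lambda'\otimes\mR$ in
$\Ls\otimes\mR$, and the resulting identification $V=V'$ is complex linear.
\end{prop}
\begin{proof}
We pull back $\kappa,\kappa',\mathbf s,\mathbf s'$ to $\mT(\Ls)$. We give
$\sL$ and $\sL'$ metrics whose curvature forms $\eta$ and $\eta'$ are
positive and translation invariant.

Write the Hodge matrix $\Phi$ from $X$ to $X'$ in period coordinates and
clear its denominators. Then $\mathbf t=(\bigwedge^k\Phi)\mathbf s$ is
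nonzero. It is proportional to $\mathbf s'$ at general unitary characters,
hence everywhere. So $\mathbf t=\theta\,\mathbf s'$, where $\theta$ is a
nonzero meromorphic section of $\kappa^*\sL\otimes\kappa'^*\sL'^{-1}$. By
Lemma \ref{plucker} (ii) we can multiply $\Phi$ by a nonzero element of
$\mC[\Ls]$ so that $\theta$ becomes holomorphic.

Let $u=\log\|\mathbf t\|$. We claim that, as functions of
$z\in\Hom(\Ls,\mC)$,
\begin{equation}\label{scaling}
t^{-2}u(\exp tz)\longrightarrow0\quad\text{in }L^1_{\rm loc}
\text{ as }t\to+\infty .
\end{equation}
Let $W=\Ker d\kappa$. For unitary $\chi_0$ the function
$w\mapsto u(\chi_0\exp w)$ is plurisubharmonic on $W$. By Lemma \ref{plucker}
(iii) it is at most $C(1+|w|)$. Its mean over the ball of radius $t$ is at
least $u(\chi_0)$. So the mean of its absolute value is at most
$2C(1+t)-u(\chi_0)$. We integrate over $\chi_0$, which is possible because
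the logarithm of the modulus of a nonzero real analytic function is locally
integrable. The real part maps $W$ onto $\Hom(\Ls,\mR)$. Hence the mean of
$|u|$ over the characters $\exp z$ with $|\mathrm{Re}\,z|\leq t$ is $O(t)$.
Since $u(\exp z)$ is periodic in $\mathrm{Im}\,z$, this proves
(\ref{scaling}).

The same argument, with $\kappa'$, applies to $\log\|\mathbf s'\|$. So
(\ref{scaling}) holds for $\log\|\theta\|$. The Poincar\'e--Lelong formula
gives
$$dd^c\log\|\theta\|^2\geq\kappa'^*\eta'-\kappa^*\eta .$$
The right side has constant coefficients in $z$, so it is unchanged by the
rescaling in (\ref{scaling}). In the limit we find
$\kappa^*\eta\geq\kappa'^*\eta'$. By symmetry equality holds, and thus
$\Ker d\kappa=\Ker d\kappa'$. The annihilators of these spaces in
$\Ls\otimes\mC$ are $\Ker(\Lambda\otimes\mC\to V)$ and
$\Ker(\Lambda'\otimes\mC\to V')$. The first one and its conjugate span
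$\Lambda\otimes\mC$, and they determine the complex structure of $V$. The
proposition follows.
\end{proof}

\subsection{Sequences of covers}
We now consider sequences of $p$-covers $X_G$ whose depth tends to infinity.
We call them \emph{deep sequences}, and we omit the index of the sequence.
Along a deep sequence $p\to\infty$. A property holds for \emph{almost all}
characters $\chi\in\widehat G=\Hom(G,\mC^*)$ if it fails for $o(|G|)$ of
them. By Weyl's criterion $\widehat G$ becomes equidistributed in
$T(\Lambda)$, so almost all $\chi\in\widehat G$ are general.

The group $G$ acts on cohomology by pull-back, and the $\chi$-eigenspace of
$H^n(X_G,\mC)$ is $H^n(X,\chi)$. Set
$$E=H^0(X_G,\omega_{X_G})=\bigoplus_{\chi\in\widehat G}E_\chi,\qquad
E^\circ=\bigoplus_{\chi\in\widehat G\text{ general}}E_\chi .$$
The dimensions of the $E_\chi$ are bounded, so
\begin{equation}\label{count}
\dim E^\circ=(k+o(1))\,|G|,\qquad\dim E/E^\circ=o(|G|).
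\end{equation}

Let $Q$ be the cup product on $\Hpr(X_G)$ and let $\|\cdot\|$ be the Hodge
norm. Every Hodge isometry preserves this norm. It is the $L^2$-norm of the
harmonic representative, for the pull-back of a fixed K\"ahler metric on $X$
of class $h$. Let $\bar\mu_i\in\Hpr(X_G)$ be the push-forward of $\mu_i$.
Then $\mu_{i,\chi}=\sum_g\chi(g)^{-1}g\bar\mu_i$ for $\chi\in\widehat G$.
Represent $\mu_i$ by a form with compact support. The translates of this
support overlap a bounded number of times. By the Cauchy--Schwarz inequality
there is a constant $C$, independent of $G$, such that
\begin{equation}\label{bessel}
\|\bar\mu_i\|\leq C,\qquad
\sum_{g\in G}Q(v,g\bar\mu_i)^2\leq C\|v\|^2\quad\text{for }v\in\Hpr(X_G).
\end{equation}

\begin{lem}\label{limit}
Let $\Lambda\to G$ and $\Lambda'\to G$ define deep sequences with the same
groups $G$. Consider finitely many sequences of elements of $\mZ[G]$ with
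bounded $\ell^2$-norm. After passing to a subsequence, there are a lattice
$\Ls$ containing $\Lambda$ and $\Lambda'$ and surjections $\Ls\to G$
extending the given ones, such that:
\begin{itemize}
\item[(i)] each of the sequences is the image of a fixed element of
$\mZ[\Ls]$;
\item[(ii)] each nonzero element of $\Ls$ has eventually nonzero image in
$G$. In particular $\widehat G$ becomes equidistributed in $T(\Ls)$.
\end{itemize}
\end{lem}
\begin{proof}
The given elements have a bounded number of terms, with bounded coefficients.
On a subsequence the number of terms and their coefficients are constant. The
group elements which occur define homomorphisms
$\Lambda\oplus\Lambda'\oplus\mZ^s\to G$. By a diagonal argument we may assume
that every element of the source has either eventually zero or eventually
nonzero image. The elements of the first kind form a finitely generated
subgroup, which therefore maps to zero eventually. Let $\Ls$ be the quotient.
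It is torsion free because $p\to\infty$. It contains $\Lambda$ and $\Lambda'$
because the sequences are deep.
\end{proof}

\begin{rmk}\label{cosets}
Let $\Lambda_1\subset\Ls$ be a subgroup. A vector $b$ with entries in
$\mZ[\Ls]$ can be written as $b=\sum_cc\,b_c$, where the $c$ lie in distinct
cosets of $\Lambda_1$ and the $b_c$ have entries in $\mZ[\Lambda_1]$. Let
$\chi_1\in T(\Lambda_1)$, and suppose that $b(\chi)$ lies in a fixed linear
subspace for all unitary extensions $\chi$ of $\chi_1$. By linear
independence of characters, every $b_c(\chi_1)$ lies in that subspace.
\end{rmk}

\begin{thm}\label{equivariant}
Let $X_G$ and $X'_G$ be deep sequences with the same groups $G$. Let
$\phi\colon\Hpr(X_G)\to\Hpr(X'_G)$ be Hodge isometries such that
$\phi(E_\chi)=E'_\chi$ for almost all $\chi\in\widehat G$. Then the following
holds along a subsequence.
\begin{itemize}
\item[(i)] There is a fixed isomorphism $\sigma\colon A\to A'$ which maps $Y$
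to a translate of $Y'$ and commutes with the projections of $\Lambda$ and
$\Lambda'$ to $G$.
\item[(ii)] If $X=X'$, the two projections to $G$ coincide, and the order of
$\phi$ is a power of $p$, then $\phi$ agrees on $E^\circ$ with an element of
$G$.
\end{itemize}
\end{thm}
\begin{proof}
Call $\chi\in\widehat G$ \emph{good} if it is general for $X$ and for $X'$
and $\phi(E_\chi)=E'_\chi$. Almost all characters are good. For
$v\in\Hpr(X'_G)$ we put
$$J_j(v)=\sum_{g\in G}Q(v,g\bar\mu'_j)\,g\in\mZ[G],\qquad\text{so that}\quad
J_j(v)(\chi)=Q(v,\mu'_{j,\chi^{-1}}).$$

\emph{Step 1: eventually $J_j(g^{-1}\phi g\bar\mu_i)=J_j(\phi\bar\mu_i)$ for
all $i,j$ and all $g\in G$.} Suppose not. Along a subsequence we have vectors
$v=(g^{-1}\phi g-\phi)\bar\mu_i$ such that the $w_j=J_j(v)$ are not all zero.
By (\ref{bessel}) the $w_j$ have bounded $\ell^2$-norm, and Lemma \ref{limit}
lifts them to fixed elements of $\mZ[\Ls]$. Let $\chi$ be good and let
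$\omega=\sum c_j\mu'_{j,\chi}\in E'_\chi$. Since $\phi^{-1}\omega\in E_\chi$,
$$\sum_jc_jw_j(\chi^{-1})=Q(v,\omega)
=Q(\bar\mu_i,\,g^{-1}\phi^{-1}g\omega-\phi^{-1}\omega)=0 .$$
The good characters of all the groups in the sequence form a dense subset of
$T(\Ls)$. By Lemma \ref{basis} (iii) the relation
$\sum c_jw_j(\chi^{-1})=0$ then holds on $E'_\chi$ for every $\chi\in T(\Ls)$
whose restriction to $\Lambda'$ is general. Remark \ref{cosets} and Corollary
\ref{norelation} give $w_j=0$ for all $j$, a contradiction.

\emph{Step 2: construction of a Hodge matrix.} Let
$N_{ij}=J_j(\phi\bar\mu_i)$. For $\chi\in\widehat G$ general for both
varieties, let $\phi_\chi\colon I_\chi\to I'_\chi$ be $\phi$ followed by the
orthogonal projection onto $I'_\chi$. It preserves the Hodge decomposition.
The kernel of the projection is the $Q$-annihilator of
$\overline{I'_\chi}=I'_{\chi^{-1}}$. By Step 1,
$$N_{ij}(\chi)=\chi(g)^{-1}Q(\phi g\bar\mu_i,\mu'_{j,\chi^{-1}})
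\quad\text{for every }g\in G.$$
Averaging over $g$ we obtain
\begin{equation}\label{matrix}
N_{ij}(\chi)=\frac1{|G|}\,Q(\phi\mu_{i,\chi},\mu'_{j,\chi^{-1}})
=\int_{X'}\phi_\chi(\mu_{i,\chi})\wedge\mu'_{j,\chi^{-1}} .
\end{equation}
By (\ref{bessel}) and a new application of Lemma \ref{limit}, we may assume
that $N$ is a fixed matrix over $\mZ[\Ls]$. Put $\Phi=NM'^{-1}$. By
(\ref{matrix}), $\Phi(\chi)$ is the matrix of $\phi_\chi$. By density and
continuity, $\Phi(\chi)$ preserves the Hodge decomposition for all
$\chi\in T(\Ls)$ with general restrictions to $\Lambda$ and $\Lambda'$. So
$\Phi$ is a Hodge matrix, and it maps $E_\chi$ isomorphically onto $E'_\chi$
for good $\chi$. The middle term of (\ref{matrix}) also equals
$|G|^{-1}Q(\mu_{i,\chi},\phi^{-1}\mu'_{j,\chi^{-1}})$. Hence in the same way
$\phi^{-1}$ gives a Hodge matrix from $X'$ to $X$ over $\Ls$.

\emph{Step 3: proof of {\rm(i)}.} By Proposition \ref{albanese} we have
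$V=V'$, and $\Lambda_1=\Lambda+\Lambda'\subset\Ls$ is a discrete subgroup of
$V$. By Remark \ref{cosets}, applied to $N$, we can write
$\Phi=\sum_cc\,\Phi_c$, where the $\Phi_c$ are Hodge matrices over
$\Lambda_1$. One of them is nonzero. By Theorem \ref{translation},
$\Lambda=\Lambda'$ inside $\Ls$, and $Y'$ is a translate of $Y$. Both
projections to $G$ are restrictions of $\Ls\to G$, so they agree.

\emph{Step 4: proof of {\rm(ii)}.} By Lemma \ref{limit} (ii) the two
embeddings of $\Lambda$ in $\Ls$ now coincide. By Theorem \ref{translation}
(ii) each $\Phi_c$ is scalar. So $\Phi$ is a scalar $b/b'$, where $b$ and
$b'$ are nonzero elements of $\mZ[\Ls]$.

Far enough in the sequence we can choose a good $\chi$ with $b'(\chi)\neq0$
which is injective on the finite set $\supp b-\supp b'$. On $E_\chi\neq0$ the
map $\phi$ is multiplication by $\zeta=b(\chi)/b'(\chi)$. This number lies in
the $p$-th cyclotomic field and its order is a power of $p$, so $\zeta^p=1$.
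For large $p$ the relation $b(\chi)=\zeta b'(\chi)$ involves fewer than $p$
distinct $p$-th roots of unity, and these are linearly independent over
$\mQ$. As $\chi$ is injective on both supports, there is a bijection
$x\mapsto x'$ from $\supp b$ to $\supp b'$ which preserves the coefficients
and satisfies $\chi(x-x')=\zeta$. By the choice of $\chi$, the difference
$x-x'$ is a constant $\lambda\in\Ls$. Thus $\Phi=\lambda$.

Let $g\in G$ be the image of $\lambda$. For every general
$\chi\in\widehat G$ the map $\phi_\chi$ is multiplication by $\chi(g)$, so it
preserves the norm. Since $\phi$ also preserves the norm, $\phi=\phi_\chi$ on
$I_\chi$. In particular $\phi=g$ on $E^\circ$.
\end{proof}

\section{The global Torelli theorem}

\subsection{Groups of Hodge isometries}
Let $X_G$ be a deep sequence of covers of an admissible variety. The group of
Hodge isometries of $\Hpr(X_G)$ preserves a lattice and a norm, so it is
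finite. A nontrivial element of $G$ is killed by only $|G|/p$ characters. By
(\ref{count}) its fixed space in $E$ has dimension $o(|G|)$, uniformly in the
element. In particular $G$ eventually acts faithfully on $E^\circ$.

We call a group $\Sigma\supset G$ of Hodge isometries \emph{geometric} if
each of its elements agrees on $E^\circ$ with an element of $G$. This defines
a surjection $\rho\colon\Sigma\to G$. By (\ref{count}) the following holds
far enough in the sequence, uniformly in $\Sigma$:
\begin{itemize}
\item[(a)] $\Ker\rho$ consists of the elements of $\Sigma$ whose fixed space
in $E$ has dimension $>\frac12\dim E$;
\item[(b)] for almost all $\chi\in\widehat G$, the space $E_\chi$ is the
whole $\chi\circ\rho$-eigenspace of $\Sigma$ in $E$.
\end{itemize}
Note that the description in (a) does not mention $G$.

\begin{prop}\label{sylow}
Far enough in a deep sequence, every $p$-group $\Sigma$ of Hodge isometries
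of $\Hpr(X_G)$ which contains $G$ is geometric.
\end{prop}
\begin{proof}
Suppose that this fails along a subsequence. Let $\Sigma_0\subsetneq\Sigma$
be the subgroup of the elements which agree on $E^\circ$ with an element of
$G$. A proper subgroup of a finite $p$-group is smaller than its normalizer.
So there is $\phi\in\Sigma\setminus\Sigma_0$ which normalizes $\Sigma_0$. By
(a), $\phi$ normalizes the kernel of $\rho\colon\Sigma_0\to G$. Conjugation
by $\phi$ thus induces an automorphism $\tau$ of $G$, whose order is a power
of $p$. By (b), $\phi(E_\chi)=E_{\chi\circ\tau^{-1}}$ for almost all $\chi$.

We apply Theorem \ref{equivariant} (i) with $X'=X$, where the second
projection is $\Lambda\to G$ followed by $\tau^{-1}$. Along a subsequence,
$\tau$ is induced by a fixed automorphism $\sigma$ of $A$ such that
$\sigma(Y)+c=Y$ for some $c$. Now $Y$ is of general type \cite[\S10]{Ue}, so
its group of automorphisms is finite. Since $Y$ generates $A$, the order of
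$\sigma$ is finite. For $p$ larger than this order we get $\tau=1$. Theorem
\ref{equivariant} (ii) then gives $\phi\in\Sigma_0$ along a subsequence, a
contradiction.
\end{proof}

\subsection{The theorem}\label{thetheorem}

\begin{proof}[Proof of Theorem B]
Suppose that no $R$ has the stated property. Then there are deep sequences of
$p$-covers $X_G$ and $X'_{G'}$ with Hodge isometric primitive lattices, such
that the conclusion fails for every term.

We identify the two lattices. Then $G$ and $G'$ are $p$-subgroups of the same
finite group of Hodge isometries. By Sylow's theorem we can change the
identification by a Hodge isometry so that $G$ and $G'$ lie in one Sylow
$p$-subgroup $\Sigma$. By Proposition \ref{sylow}, $\Sigma$ is eventually
geometric for both covers. We obtain surjections $\rho\colon\Sigma\to G$ and
$\rho'\colon\Sigma\to G'$. Since $E=E'$, they have the same kernel by (a). So
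we can identify $G$ with $G'$ in such a way that $\rho=\rho'$. By (b),
$E_\chi=E'_\chi$ for almost all $\chi$.

Theorem \ref{equivariant} (i) now gives, along a subsequence, an isomorphism
$A\to A'$ which maps $Y$ to a translate of $Y'$ and $\Ker(\Lambda\to G)$ to
$\Ker(\Lambda'\to G')$. The Albanese morphisms have degree $1$, so it induces
a birational map $X\dashrightarrow X'$, and this map lifts to the covers.
This is a contradiction.
\end{proof}

\subsection{Families}\label{families}

\begin{proof}[Proof of Theorem C]
We may replace $B$ by a finite disjoint union of smooth quasi-projective
varieties which maps onto it, and assume that $\pi$ has a section. We pull
back multiplication by $p$ along the relative Albanese morphism. This gives a
smooth projective family with fibers $X_{b,p}$. So the lattices
$\Hpr(X_{b,p})$ form a polarized variation of Hodge structure.

On $B\times B$ consider the variation of weight $0$ with fibers
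$$\Hom(\Hpr(X_{b,p}),\Hpr(X_{b',p})).$$
By \cite[Theorem 1.1]{CDK}, its integral Hodge classes of bounded norm form
an algebraic variety which is finite over $B\times B$. The squared norm of a
Hodge isometry is the rank of the lattice, and to be an isometry is a locally
constant condition. Hence the set $Z_p$ of pairs $(b,b')$ with Hodge
isometric lattices is Zariski closed. By noetherianity,
$\bigcap_pZ_p=Z_{p_1}\cap\dots\cap Z_{p_s}$ for finitely many primes. If
$(b,b')$ lies in this set and both fibers are admissible, we apply Theorem B
with $p$ large.
\end{proof}

\begin{cor}\label{moduli}
Fix a Hilbert polynomial. There are primes $p_1,\dots,p_s$ such that the
period map
$$X\longmapsto\big(\Hpr(X_{\Lambda/p_1\Lambda}),\dots,
\Hpr(X_{\Lambda/p_s\Lambda})\big)$$
is injective on the set of isomorphism classes of admissible canonically
polarized varieties with that Hilbert polynomial.
\end{cor}
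\begin{proof}
By Matsusaka's theorem these varieties are fibers of one family over a base
of finite type. Birational smooth varieties with ample canonical bundle are
isomorphic, so the claim follows from Theorem C.
\end{proof}

\subsection{Examples}\label{examples}
A smooth complete intersection of ample divisors in an abelian variety, of
dimension at least $2$, is admissible unless it is stable under a nonzero
translation. Indeed, by the Lefschetz theorem, the ambient variety is its
Albanese variety. Products of admissible varieties are admissible.

The symmetric product $C^{(n)}$ of a curve of genus $g>n$ is admissible,
because a translation which preserves $W_n$ preserves the theta divisor
$W_{g-1}$. This includes hyperelliptic curves, whose symmetric products are
pointed out in \cite{RZ} as counterexamples to the infinitesimal Torelli
theorem.

Finally, let $X$ be any variety of general type with Albanese morphism of
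degree $1$. The stabilizer $\Delta\subset A$ of $Y$ is a finite group of
birational automorphisms of $X$. So $X$ is admissible if it has no nontrivial
birational automorphism. In general a resolution of $Y/\Delta$ has Albanese
variety $A/\Delta$ and is admissible, and $X$ is birational to an \'etale
cover of it with group $\Delta$.

\end{document}
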